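\documentclass[english]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{Def}{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sk}{\mathbb{S}^{k}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{On radius pinching and uniqueness of stable CMC hypersurfaces in
asymptotically flat manifolds of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study stable constant mean curvature hypersurfaces in an asymptotically
flat manifold of dimension $n\geq3$. The metric is
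$g_{ij}=\delta_{ij}+O_{2}(|x|^{-q})$ with $q>\frac{n-2}{2}$, the scalar
curvature $R$ is integrable and may change sign, and the mass $m$ is not $0$.
We prove that a stable CMC hypersurface enclosing a large compact set is a
sphere whose outer and inner radii have ratio close to $1$. If $m>0$ and
$\limsup|x|^{n}R<2n(n-1)m$, such a hypersurface is determined by its mean
curvature. The range of $q$ and the constant $2n(n-1)$ are optimal. Under the
same assumptions we show that isoperimetric regions of large volume are unique.
\end{abstract}

\section{Introduction}

Asymptotically flat manifolds are the initial data of isolated systems in
general relativity. Huisken and Yau \cite{HY} showed that an asymptotically
Schwarzschild 3-manifold of positive mass is foliated near infinity by stable
constant mean curvature (CMC) spheres. The foliation was later constructed
under weaker assumptions by Huang \cite{Huang} and Nerz \cite{Nerz}, and in
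every dimension by Eichmair and Metzger \cite{EM} and by Eichmair and Koerber
\cite{EK}. One wants to know that its leaves are the only stable CMC
hypersurfaces $\Sigma$ which enclose a large compact set. The difficulty is
that the radii
\[
r_{0}=\min_{\Sigma}|x|,\qquad r_{1}=\max_{\Sigma}|x|
\]
might be of very different sizes. The uniqueness theorems of
\cite{HY,Huang,Nerz} assume a relation between them.

In dimension three this assumption has been removed in three cases. Qing and
Tian \cite{QT} treated asymptotically Schwarzschild metrics; see also
\cite{CE}. Ma \cite{Ma} proved that $r_{1}/r_{0}\to1$ for stable CMC spheres
when $g_{ij}-\delta_{ij}=O_{4}(|x|^{-1})$, $R=O(|x|^{-3-\tau})$ with $\tau>0$,
and $m\neq0$. Eichmair and Koerber \cite[Theorem 12]{EK} reached all decay
rates $q>\frac12$ when $R\geq0$. If $R$ changes sign and $q<1$, their result
\cite[Theorem 14]{EK} needs $R=O(|x|^{-5/2-q})$ and area radius less than
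$r_{0}^{s}$ for some $s<1+\frac{3(2q-1)}{4(1-q)}$. For $4\leq n\leq7$ they
obtain local uniqueness. The survey \cite{CM} gives a recent account. Here we
remove the radius condition for all dimensions and all decay rates at which
the mass is defined, with no assumption on the sign of $R$ or on the topology
of $\Sigma$.

\begin{Def}
A smooth connected complete Riemannian manifold $(M,g)$ of dimension $n\geq3$
is $C_{q}^{2}$-asymptotically flat ($C_{q}^{2}$-AF), where $q>\frac{n-2}{2}$,
if its scalar curvature $R$ is integrable and the complement of a compact set
$K'$ is diffeomorphic to $\RR^{n}\setminus\overline{B}_{1}$ in such a way that
\[
g_{ij}=\delta_{ij}+h_{ij},\qquad
|h|+|x||\partial h|+|x|^{2}|\partial^{2}h|\leq C|x|^{-q}.
\]
\end{Def}

We write $M_{r}=K'\cup\{|x|\leq r\}$, and $\omega$ for the area of the unit
sphere in $\RR^{n}$. A subscript $e$ refers to the Euclidean metric. The mass
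(see \cite{Bartnik}) is
\begin{equation}\label{mass}
m=\lim_{r\to\infty}\frac{1}{2(n-1)\omega}\int_{|x|=r}U\cdot\nu_{e}\,d\mu_{e},
\qquad U_{i}=h_{ij,j}-h_{jj,i}.
\end{equation}
A closed embedded hypersurface $\Sigma$, possibly disconnected,
\emph{encloses} $K$ if it bounds a bounded smooth open set $\Omega\supset K$.
Its second fundamental form $A$ and mean curvature $H=\tr A$ are taken with
respect to the outward normal $\nu$. If $H$ is constant, $\Sigma$ is called
\emph{stable} when
\[
Q(f):=-\int_{\Sigma}fLf\,d\mu\geq0\quad\text{whenever }\int_{\Sigma}f\,d\mu=0,
\qquad L=\Delta+|A|^{2}+Ric(\nu,\nu).
\]

Our main theorem is the following.

\begin{thm}\label{pinching}
Let $(M,g)$ be $C_{q}^{2}$-AF with $m\neq0$. For every $\eta>0$ there is a
compact set $K$ such that each stable CMC hypersurface enclosing $K$ is
diffeomorphic to a sphere, has $H>0$, and satisfies
\[
(1-\eta)\frac{n-1}{H}\leq r_{0}\leq r_{1}\leq(1+\eta)\frac{n-1}{H}.
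\]
\end{thm}

\begin{rmk}
Euclidean space shows that $m\neq0$ is needed. It also shows that the theorem
fails at $q=\frac{n-2}{2}$: as in \cite{DS}, choose coordinates in which the
Euclidean radius is $|x|+|x|^{1-q}$; then \eqref{mass} gives $m=q^{2}/2$.
There can be other large CMC spheres if one drops the condition of enclosing
$K$ \cite{BE,CS} or stability \cite{Ma2}. For $n=3$, an immersed stable CMC
sphere with large $r_{0}$ is embedded, by the Willmore energy estimate in
\cite[Section 2]{Ma} and \cite{LY}. So the main theorem of \cite{Ma} is a
special case of Theorem \ref{pinching}.
\end{rmk}

To pass from pinching to uniqueness we need the one-sided bound
\begin{equation}\label{threshold}
\limsup_{|x|\to\infty}\frac{|x|^{n}R(x)}{m}<2n(n-1).
\end{equation}
It holds if $R=o(|x|^{-n})$, and also if $mR\leq0$ near infinity.

\begin{thm}\label{unique}
Let $(M,g)$ be $C_{q}^{2}$-AF with $m\neq0$, and assume \eqref{threshold}.
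Then there is a compact set $K$ with the following properties.
\begin{enumerate}
\item If $m>0$, there is a family $\{\Sigma_{\lambda}\}_{\lambda>\lambda_{0}}$
of strictly stable CMC spheres enclosing $K'$, with $H=(n-1)/\lambda$ and
$r_{0}/\lambda\to1$, which contains every stable CMC hypersurface enclosing
$K$. The enclosed volume increases strictly with $\lambda$. If
$R=o(|x|^{-n})$, the family foliates the complement of a compact set.
\item If $m<0$, no stable CMC hypersurface encloses $K$.
\end{enumerate}
\end{thm}

These two theorems involve only the end of $M$. They have the following
consequence for the known foliations.

\begin{cor}\label{foliations}
In the settings of \cite{Huang}, \cite{Nerz} and \cite{EK}, with $m>0$, every
stable CMC hypersurface enclosing a sufficiently large compact set is a leaf
of the foliation constructed there.
\end{cor}

We also obtain a description of large isoperimetric regions. Let $P$ denote
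perimeter and let $I(V)=\inf\{P(E):E\subset M,\ \vol(E)=V\}$.

\begin{thm}\label{iso}
Let $(M,g)$ be $C_{q}^{2}$-AF and write $V=\omega\Lambda^{n}/n$. As
$V\to\infty$,
\begin{equation}\label{profile}
I(V)=\omega\Lambda^{n-1}-\frac{(n-1)\omega}{2}\max\{m,0\}\,\Lambda+o(\Lambda).
\end{equation}
If $m>0$ and $V$ is large, the infimum is attained, and every minimizer is
bounded by a smooth stable CMC sphere which encloses $K'$ and has
$r_{0},r_{1}=(1+o(1))\Lambda$. If \eqref{threshold} also holds, the minimizer
is unique and its boundary is one of the $\Sigma_{\lambda}$.
\end{thm}

Uniqueness of large isoperimetric regions was known for asymptotically
Schwarzschild metrics in all dimensions \cite{EM}, and for $n=3$ from the work
of Chodosh, Eichmair, Shi and Yu \cite{CESY} and of Yu \cite{Yu}. For
$4\leq n\leq7$, $q>n-3$ and $R\geq0$, it is shown in \cite{EK2} that their
boundaries leave every compact set. Existence for $m>0$ is due to Carlotto,
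Chodosh and Eichmair \cite{CCE}. For $n=3$ and $R\geq0$, \eqref{profile}
expresses the equality of $m$ with Huisken's isoperimetric mass; see
\cite{FST,JL,CESY}.

Finally, the strict inequality in \eqref{threshold} cannot be relaxed.

\begin{thm}\label{sharp}
For each $n\geq3$ and $m\neq0$ there is a metric on $\RR^{n}$ of mass $m$,
which is $C_{q}^{2}$-AF for all $q\in(\frac{n-2}{2},n-2)$, such that the two
sides of \eqref{threshold} are equal and the following holds. If $m>0$, then
$R\geq0$, and every compact set is enclosed by infinitely many stable CMC
spheres with the same mean curvature, all bounding isoperimetric regions of
the same volume. If $m<0$, every compact set is enclosed by a strictly stable
CMC sphere.
\end{thm}

We now describe the proof. As in \cite{HY,QT,Ma,EK}, the mass is detected by
the integral
\begin{equation}\label{central}
\int_{\Sigma}(H-H_{e})\,\nu_{e}\,d\mu_{e},
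\end{equation}
which vanishes when $H$ is constant. To evaluate it for all
$q>\frac{n-2}{2}$ we prove that, with $\lambda=(n-1)/H$,
\begin{equation}\label{goal}
|A_{e}-\lambda^{-1}\delta|\leq C|x|^{-1-q}\quad\text{on }\Sigma,
\end{equation}
however large $r_{1}/r_{0}$ may be. The earlier arguments start from
conformal maps and the Gauss--Bonnet theorem, which are not available here.
In Section 2 we instead deduce a Poincar\'e inequality from stability and use
it to bound the enclosed volume. The test function of Barbosa and do Carmo
\cite{BdC} then gives an integral curvature estimate. In Section 3 we blow
down at all scales, as Qing and Tian did, and show that the limits are spheres
or hyperplanes of multiplicity one. In Section 4 we derive \eqref{goal} from a
Liouville theorem on these limits. This replaces the harmonic map analysis of
\cite{QT,Ma}. In Section 5 we evaluate \eqref{central} by the integration by
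parts of \cite{Ma,EK} and prove Theorem \ref{pinching}. Section 6 proves
Theorem \ref{unique} by a Lyapunov--Schmidt reduction in the manner of
\cite{Ye,BE,EK}. Section 7 proves Theorems \ref{iso} and \ref{sharp}, using
the quantitative isoperimetric inequality of Fusco and Julin \cite{FJ}.

\section{Curvature estimates}

From now on $k=n-1$. Since we may decrease $q$, we assume
\[
\frac{k-1}{2}<q<\frac{k}{2}.
\]
In particular $1+q<k$ and $q\neq1$. After multiplying $h$ by a cut-off
function which vanishes on a large ball, we regard $g=\delta+h$ as a metric on
$\RR^{n}$. The function $\cR=\dv_{e}U=h_{ij,ij}-h_{ii,jj}$ equals
$R+O(|x|^{-2-2q})$, and $2+2q>n$. Hence
\begin{equation}\label{totalR}
\cR\in L^{1}(\RR^{n}),\qquad\int_{\RR^{n}}\cR\,dx=2k\omega m.
\end{equation}
On any hypersurface the two second fundamental forms are related by
\begin{equation}\label{AAe}
A=(g^{ij}\nu_{e}^{i}\nu_{e}^{j})^{-1/2}
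\bigl(A_{e}-\nu_{e}^{l}\,\Gamma^{l}|_{T\Sigma}\bigr),
\end{equation}
where $\Gamma_{ij}^{l}$ are the Christoffel symbols of $g$.

In Sections 2--4, $\Sigma=\partial\Omega$ is a stable CMC hypersurface with
$\Omega\supset B_{r_{0}}$ and $r_{0}$ large. Balls are Euclidean, $|\Omega|$
is Lebesgue measure, and $X=x^{i}\partial_{i}$. The positive constants $c,C$
depend only on $g$. The mass plays no role until Section 5.

Let $\Theta(y,r)=|\Sigma\cap B_{r}(y)|_{e}/(\alpha_{k}r^{k})$, where
$\alpha_{k}$ is the volume of the unit ball in $\RR^{k}$.

\begin{lem}\label{mono}
Suppose that $y=0$, or that $y\in\Sigma$ and $s\leq|y|/2$. Then
\[
\Theta(y,r)\leq\exp\bigl(C(r_{0}^{-q}+|H|s)\bigr)\,\Theta(y,s)
\qquad\text{for }0<r\leq s.
\]
The same holds for each component of $\Sigma$.
\end{lem}

\begin{proof}
Let $y=0$. Along $\Sigma$ we have $|g-\delta|+|x||\partial g|\leq\eta(|x|)$,
where $\eta(t)=Ct^{-q}$ for $t\geq r_{0}$ and $\eta(t)=0$ otherwise. We use
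only that
\begin{equation}\label{dini}
\sup_{(0,s)}\eta+\int_{0}^{s}\eta(t)\frac{dt}{t}\leq Cr_{0}^{-q}.
\end{equation}
Choose $C_{1}$ with $\dv_{\Sigma}X\geq k(1-C_{1}\eta(|x|))$, and put
$b(t)=\int_{\Sigma\cap B_{t}}(1-C_{1}\eta(|x|))\,d\mu$. For almost every $t$,
the divergence theorem on $\Sigma\cap B_{t}$ and the coarea formula give
\begin{align*}
kb(t)&\leq C|H|t\,b(t)+(1+C\eta(t))\,t\,|\Sigma\cap\partial B_{t}|\\
&\leq C|H|t\,b(t)+(1+C\eta(t))\,t\,b'(t).
\end{align*}
So $(\log b)'\geq k/t-C\eta/t-C|H|$ where $b>0$. As $b$ is nondecreasing, we
may integrate this inequality. The claim follows because
$b(t)=(1+O(r_{0}^{-q}))|\Sigma\cap B_{t}|_{e}$.

For $y\in\Sigma$ use the coordinates $z=g(y)^{1/2}(x-y)$. On $B_{|y|/2}(y)$
the same argument applies with $\eta(t)=C|y|^{-1-q}t$, which satisfies
\eqref{dini}. The change of coordinates alters radii and areas by factors
$1+O(r_{0}^{-q})$. This proves the claim when $r\leq(1-Cr_{0}^{-q})s$, and for
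larger $r$ it is trivial.
\end{proof}

Next we turn stability into a Poincar\'e inequality. A bar denotes the mean
value over $\Sigma$, and the oscillation over the empty set is $0$.

\begin{lem}\label{poincare}
We have $H>0$. With $\lambda=k/H$,
\begin{equation}\label{weighted}
\lambda|\Sigma|\leq C|\Omega|,\qquad
\int_{\Sigma}|x|^{-2-q}d\mu\leq Cr_{0}^{-q}\lambda^{-2}|\Sigma|,
\end{equation}
and every smooth function $f$ on $\Sigma$ satisfies
\begin{equation}\label{poinc}
\int_{\Sigma}(f-\bar{f})^{2}d\mu\leq C\lambda^{2}\int_{\Sigma}|\nabla f|^{2}d\mu
+Cr_{0}^{-q}|\Sigma|\Bigl(\osc_{\Sigma\cap B_{\lambda}}f\Bigr)^{2}.
\end{equation}
\end{lem}

\begin{proof}
Let $\phi=g(X,\nu)$. Since $\Omega\supset B_{r_{0}}$, we have
$\int_{\Omega}|x|^{-q}dx\leq Cr_{0}^{-q}|\Omega|$. The divergence theorems on
$\Sigma$ and on $\Omega$ therefore give
\begin{equation}\label{mink}
H\int_{\Sigma}\phi\,d\mu=(k+O(r_{0}^{-q}))|\Sigma|,\qquad
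\int_{\Sigma}\phi\,d\mu=(n+O(r_{0}^{-q}))|\Omega|.
\end{equation}
Thus $H>0$ and $\lambda|\Sigma|\leq C|\Omega|$. By Lemma \ref{mono} and
$k\geq2$, we have
$|\Sigma\cap B_{r}|\leq C(r/\lambda)^{2}|\Sigma\cap B_{\lambda}|$ for
$r\leq\lambda$. Summing over dyadic annuli,
\[
\int_{\Sigma\cap B_{\lambda}}|x|^{-2-q}d\mu
\leq Cr_{0}^{-q}\lambda^{-2}|\Sigma\cap B_{\lambda}|.
\]
On $\Sigma\cap B_{\lambda}$ we have $\sup f^{2}\leq2\inf f^{2}+2(\osc f)^{2}$,
and on the rest of $\Sigma$ we have $|x|^{-2-q}\leq r_{0}^{-q}\lambda^{-2}$.
Hence
\[
\int_{\Sigma}|x|^{-2-q}f^{2}d\mu\leq Cr_{0}^{-q}\lambda^{-2}
\Bigl(\int_{\Sigma}f^{2}d\mu
+|\Sigma|\bigl(\osc_{\Sigma\cap B_{\lambda}}f\bigr)^{2}\Bigr).
\]
Taking $f=1$ completes \eqref{weighted}. If $\bar{f}=0$, stability and
$|A|^{2}\geq k\lambda^{-2}$ give
\[
k\lambda^{-2}\int_{\Sigma}f^{2}d\mu\leq\int_{\Sigma}|\nabla f|^{2}d\mu
+C\int_{\Sigma}|x|^{-2-q}f^{2}d\mu.
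\]
For large $r_{0}$ the last two inequalities imply \eqref{poinc}.
\end{proof}

\begin{lem}\label{size}
$\Sigma$ is connected, $c\lambda^{k}\leq|\Sigma|\leq C\lambda^{k}$,
$r_{1}\leq C\lambda$, and $|\Sigma\cap B_{r}|\leq Cr^{k}$ for all $r>0$.
\end{lem}

\begin{proof}
Apply \eqref{poinc} to the coordinate functions. Together with the Euclidean
divergence theorem and \eqref{weighted}, this gives
\begin{align*}
c|\Omega|^{1+1/n}&\leq(n+1)\int_{\Omega}|x-\bar{x}|\,dx
=\int_{\Sigma}|x-\bar{x}|\,(x-\bar{x})\cdot\nu_{e}\,d\mu_{e}\\
&\leq C\lambda^{2}|\Sigma|\leq C\lambda|\Omega|.
\end{align*}
So $|\Omega|\leq C\lambda^{n}$. It follows that $|\Sigma|\leq C\lambda^{k}$
and $r_{0}\leq C\lambda$. Lemma \ref{mono} now gives
$|\Sigma\cap B_{r}|\leq Cr^{k}$.

Let $y$ lie on a component $\Sigma'$. If $|y|\geq\lambda$, Lemma \ref{mono}
gives
\begin{equation}\label{lower}
|\Sigma'\cap B_{\lambda/2}(y)|\geq c\lambda^{k}.
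\end{equation}
If $|y|<\lambda$, it gives first $|\Sigma'\cap B_{2|y|}|\geq c|y|^{k}$ and
then $|\Sigma'\cap B_{2\lambda}|\geq c\lambda^{k}$. So each component has area
at least $c\lambda^{k}$. If there were more than one, the characteristic
function of a component would violate \eqref{poinc} for large $r_{0}$. Thus
$\Sigma$ is connected, and $|x|$ takes every value in $[r_{0},r_{1}]$ on it.
Applying \eqref{lower} at points whose norms differ by at least $\lambda$, we
get $r_{1}\leq r_{0}+C\lambda\leq C\lambda$.
\end{proof}

We measure the deviation of $\Sigma$ from a sphere of radius $\lambda$ by
\[
T=A_{e}-\lambda^{-1}\delta|_{T\Sigma},\qquad Z=\nu_{e}-\lambda^{-1}x.
\]
Viewed as an endomorphism of $T\Sigma$, $T$ is the differential of $Z$.

\begin{lem}\label{L2}
We have
\[
\lambda^{2}\int_{\Sigma}|T|^{2}d\mu+\int_{\Sigma}|Z-\bar{Z}|^{2}d\mu
\leq Cr_{0}^{-q}\lambda^{k}.
\]
\end{lem}

\begin{proof}
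Let $\mathring{A}$ be the trace-free part of $A$. By \eqref{AAe} and
$|x|\leq C\lambda$,
\begin{equation}\label{TA}
|T|\leq C|\mathring{A}|+C|x|^{-1-q}.
\end{equation}
The mean curvature of $e^{t}\Sigma$ in $g$ is $e^{-t}$ times that of $\Sigma$
in the metric $\delta_{ij}+h_{ij}(e^{t}x)$. Differentiating at $t=0$ and using
\eqref{AAe}, we find
\[
L\phi=H+E,\qquad|E|\leq C|x|^{-q}|\mathring{A}|+C|x|^{-1-q}.
\]
Let $\gamma=1/\bar{\phi}$. By \eqref{mink},
$\gamma=(1+O(r_{0}^{-q}))H/k$, so $|\gamma\phi|\leq C$. The function
$1-\gamma\phi$ has mean zero and $L$ is self-adjoint. Hence
\begin{align*}
0&\geq\int_{\Sigma}\bigl(L1-2\gamma L\phi+\gamma^{2}\phi L\phi\bigr)d\mu\\
&=\int_{\Sigma}\Bigl(|\mathring{A}|^{2}+\Bigl(\frac{H}{k}-\gamma\Bigr)H
+Ric(\nu,\nu)+\gamma(\gamma\phi-2)E\Bigr)d\mu.
\end{align*}
The last term in the integrand is at most
$\frac12|\mathring{A}|^{2}+C|x|^{-2-q}$ in absolute value. So \eqref{weighted}
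gives $\int_{\Sigma}|\mathring{A}|^{2}d\mu\leq Cr_{0}^{-q}\lambda^{k-2}$, and
\eqref{TA} gives the bound for $T$. Since $|Z|\leq C$ and $dZ=T$, the bound
for $Z$ follows from \eqref{poinc}.
\end{proof}

\section{Blow down analysis}

Let $\Sigma_{j}=\partial\Omega_{j}$ be a sequence as above with
$r_{0}(\Sigma_{j})\to\infty$. We pass to subsequences without changing
notation. We begin with the largest scale.

\begin{lem}\label{big}
The area measures of $\lambda_{j}^{-1}\Sigma_{j}$ subconverge to the area
measure of a unit sphere.
\end{lem}

\begin{proof}
By Lemma \ref{size} these measures are supported in a fixed ball and
subconverge to a measure $\mu\neq0$. The sets $\lambda_{j}^{-1}\Omega_{j}$
subconverge in $L^{1}$ to a bounded set $G$, and $-\bar{Z}_{j}\to a\in\RR^{n}$.
By Lemma \ref{L2}, $\nu_{e}(y)-(y-a)$ tends to $0$ in
$L^{2}(\lambda_{j}^{-1}\Sigma_{j})$. Therefore
\[
\spt\mu\subset\partial B_{1}(a),\qquad-D\chi_{G}=(y-a)\mu.
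\]
So $\chi_{G}$ is constant on each side of $\partial B_{1}(a)$ and is not
constant on $\RR^{n}$. Hence $G=B_{1}(a)$, and $\mu=|D\chi_{G}|$ is the area
measure of its boundary.
\end{proof}

Now take any points $x_{j}\in\Sigma_{j}$, and put $s_{j}=|x_{j}|$ and
$N_{j}=s_{j}^{-1}\Sigma_{j}$. Then $N_{j}$ has constant mean curvature
$ks_{j}/\lambda_{j}\leq C$ in the metric $g_{j}(y)=\delta+h(s_{j}y)$, and
\begin{equation}\label{gj}
g_{j}-\delta=O(s_{j}^{-q})\quad\text{in }C_{loc}^{2}(\RR^{n}\setminus\{0\}).
\end{equation}

\begin{lem}\label{measure}
The area measures of $N_{j}$ subconverge to the area measure of a hypersurface
$\Pi$, which is a round sphere or a hyperplane.
\end{lem}

\begin{proof}
By Lemma \ref{big} we may assume $s_{j}/\lambda_{j}\to0$. Fix $r,\tau>0$ and
use Lemma \ref{mono} at the origin to compare the radii $rs_{j}$ and
$\tau\lambda_{j}$. Letting $j\to\infty$ and then $\tau\to0$, we obtain from
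Lemma \ref{big} that $\limsup|N_{j}\cap B_{r}|_{e}\leq\alpha_{k}r^{k}$. So
$N_{j}$ subconverges to a varifold $\mathbf{V}$ whose weight $\mu$ satisfies
\begin{equation}\label{upper}
\mu(B_{r})\leq\alpha_{k}r^{k}\qquad\text{for all }r>0.
\end{equation}
By \eqref{gj}, $\mathbf{V}$ is stationary away from the origin. Since $k\geq2$,
\eqref{upper} and a cut-off argument show that it is stationary in $\RR^{n}$.

Let $y\neq0$ be a limit of points of $N_{j}$. This includes $\lim x_{j}/s_{j}$
and all points of $\spt\mu\setminus\{0\}$. By Lemma \ref{mono}, $\mu$ has
density at least $1$ at $y$. In particular $\mu\neq0$. By \eqref{upper} the
density at infinity is at most $1$. The monotonicity formula for stationary
varifolds \cite{Simon} now shows that $\mu(B_{r}(y))=\alpha_{k}r^{k}$ for all
$r$, and that $z-y\in\pi$ for $\mathbf{V}$-almost every pair $(z,\pi)$ of a
point and a $k$-plane. Using a countable dense set of points $y$, we see that
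$\spt\mu$ lies in one hyperplane $\Pi=z+\pi$. The equalities
$\mu(B_{r}(y))=\alpha_{k}r^{k}$ then force $\mu$ to be the area measure of
$\Pi$.
\end{proof}

\begin{lem}\label{smooth}
Let $0<\alpha<1$. On compact subsets of $\RR^{n}\setminus\{0\}$, the
hypersurfaces $N_{j}$ have uniform $C^{2,\alpha}$ bounds and converge to $\Pi$
in $C^{2}$ with multiplicity one.
\end{lem}

\begin{proof}
Where $|A_{e}|$ is bounded, $N_{j}$ is a union of graphs of a definite size.
By \eqref{AAe} and \eqref{gj} they solve uniformly elliptic equations with
uniformly Lipschitz coefficients, so Schauder estimates bound them in
$C^{2,\alpha}$. Lemma \ref{measure} then shows that there is exactly one sheet
and that it converges to $\Pi$. It remains to bound $|A_{e}|$, which we do by
White's argument \cite{White}.

Suppose that $|A_{e}|$ is unbounded on a compact subset of
$\RR^{n}\setminus\{0\}$. The usual point selection gives $y_{j}\in N_{j}$ with
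$y_{j}\to y\neq0$ and $\kappa_{j}=|A_{e}|(y_{j})\to\infty$, such that
$\kappa_{j}(N_{j}-y_{j})$ has $|A_{e}|\leq2$ on balls exhausting $\RR^{n}$.
For fixed $r$ and small $\tau$, Lemmas \ref{mono} and \ref{measure} give
\[
\limsup_{j\to\infty}\frac{|\kappa_{j}(N_{j}-y_{j})\cap B_{r}|_{e}}{\alpha_{k}r^{k}}
\leq e^{C\tau}\,\frac{|\Pi\cap\overline{B}_{\tau}(y)|_{e}}{\alpha_{k}\tau^{k}}.
\]
The limit of the right side as $\tau\to0$ is at most $1$. By Schauder
estimates, $\kappa_{j}(N_{j}-y_{j})$ subconverges in $C_{loc}^{2}$ to a
minimal hypersurface of $\RR^{n}$ through $0$, with $|A_{e}|(0)=1$ and with
all area ratios about $0$ at most $1$. By the monotonicity formula it is a
cone. A cone which is smooth at its vertex is flat, a contradiction.
\end{proof}

\begin{cor}\label{paths}
If $r_{0}$ is large, any $x,x'\in\Sigma$ with $|x|\leq|x'|\leq2|x|$ are joined
by a path in $\Sigma\setminus B_{|x|/2}$ of length at most $C|x|$.
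\end{cor}

\begin{proof}
Otherwise there are $\Sigma_{j}$ with $r_{0}\to\infty$ and points
$x_{j},x_{j}'$ for which this fails with $C=j$. Blow down by $s_{j}=|x_{j}|$.
The two points subconverge to points of $\Pi\setminus B_{1}$, which is path
connected because $k\geq2$. By Lemma \ref{smooth}, a path joining the limits
gives paths of bounded length in $N_{j}\setminus B_{1/2}$, a contradiction.
\end{proof}

\section{Asymptotic analysis}

We now show that, on every scale, $\Sigma$ differs from a round sphere by no
more than $g$ differs from the Euclidean metric.

\begin{thm}\label{pointwise}
If $r_{0}$ is large, there is $p\in\RR^{n}$ with $|p|\leq C\lambda$ such that
on $\Sigma$
\[
|T|\leq C|x|^{-1-q},\qquad
\Bigl|\nu_{e}-\frac{x-p}{\lambda}\Bigr|\leq C|x|^{-q}.
\]
\end{thm}

\begin{proof}
All norms and differential operators in this proof are Euclidean. Suppose that
the first estimate fails. Then there are $\Sigma_{j}$ with $r_{0}\to\infty$
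and
\[
D_{j}=\max_{\Sigma_{j}}|x|^{1+q}|T|\to\infty.
\]
Let the maximum be attained at $x_{j}$, and define $s_{j}$, $N_{j}$, $\Pi$ as
in Section 3. On $N_{j}$ put
\[
W_{j}(y)=D_{j}^{-1}s_{j}^{q}\bigl(Z(s_{j}y)-Z(x_{j})\bigr),\qquad
T_{j}=dW_{j},\qquad\tau_{j}=\tr T_{j}.
\]
Then $|T_{j}|\leq|y|^{-1-q}$, with equality at $x_{j}/s_{j}$. As
$\Pi\setminus\{0\}$ is connected, $W_{j}$ is locally uniformly bounded away
from the origin.

The function $\tau_{j}$ is $D_{j}^{-1}s_{j}^{q}$ times the difference of the
mean curvatures of $N_{j}$ in $\delta$ and in $g_{j}$. By \eqref{AAe},
\eqref{gj} and Lemma \ref{smooth}, this difference is $O(s_{j}^{-q})$ in
$C_{loc}^{0,\alpha}$. So $\tau_{j}\to0$ in $C_{loc}^{0,\alpha}$.

The identities $\Delta\nu_{e}=\nabla H_{e}-|A_{e}|^{2}\nu_{e}$ and
$\Delta x=-H_{e}\nu_{e}$ give
$\Delta Z=\nabla\tr T-\langle T,A_{e}\rangle\nu_{e}$. Let $e_{i}^{\top}$ be
the tangential part of the $i$-th coordinate vector. Since
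$\dv e_{i}^{\top}=-H_{e}\nu_{e}^{i}$, the components of $W_{j}$ satisfy
\[
\Delta W_{j}^{i}=\dv(\tau_{j}e_{i}^{\top})
+\bigl(\tau_{j}H_{e}-\langle T_{j},A_{e}\rangle\bigr)\nu_{e}^{i}
\qquad\text{on }N_{j}.
\]
The interior estimate for equations in divergence form
\cite[Theorem 8.32]{GT} bounds $W_{j}$ in $C_{loc}^{1,\alpha}$. Thus $W_{j}$
subconverges in $C_{loc}^{1}$ to a map $W:\Pi\setminus\{0\}\to\RR^{n}$ with
\begin{equation}\label{dW}
|dW|\leq|y|^{-1-q},\qquad\text{with equality at some point.}
\end{equation}
The limit of $T_{j}$ is trace-free and $\Pi$ is umbilic, so
$\langle T_{j},A_{e}\rangle\to0$. Hence $W$ is harmonic on
$\Pi\setminus\{0\}$.

If $0\in\Pi$, then $|W|\leq C(1+|y|^{1-q})$ near $0$. Because $q<k-1$, this is
bounded when $k=2$ and is $o(|y|^{2-k})$ when $k\geq3$. So the singularity is
removable, and in all cases $W$ is harmonic on $\Pi$. If $\Pi$ is a sphere,
$W$ is constant. If $\Pi$ is a hyperplane, the components of $dW$ are harmonic
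and tend to $0$ at infinity, so again $dW=0$. This contradicts \eqref{dW} and
proves the first estimate.

By Corollary \ref{paths} and $dZ=T$, we now have
$|Z(x)-Z(x')|\leq C|x|^{-q}$ whenever $|x|\leq|x'|\leq2|x|$. Fix
$x_{*}\in\Sigma$ with $|x_{*}|=r_{1}$. Since $\Sigma$ is connected, we can go
from any $x\in\Sigma$ to $x_{*}$ through points of norms
$2|x|,4|x|,\ldots$ Summing a geometric series gives
$|Z(x)-Z(x_{*})|\leq C|x|^{-q}$. This is the second estimate with
$p=-\lambda Z(x_{*})$.
\end{proof}

\section{Mass integral}

The following identity holds whether or not $H$ is constant. We keep the error
term explicit because it will be differentiated in Section 6.

\begin{lem}\label{fluxlem}
Let $\Sigma=\partial\Omega$ be a closed hypersurface, $p\in\RR^{n}$ and
$\lambda>0$. Put $T=A_{e}-\lambda^{-1}\delta|_{T\Sigma}$ and
$Z_{p}=\nu_{e}-(x-p)/\lambda$. Then
\begin{equation}\label{flux}
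\int_{\Sigma}H\nu_{e}\,d\mu_{e}
=-\frac{1}{2\lambda}\int_{\Omega}(x-p)\cR\,dx+\int_{\Sigma}\mathcal{E}\,d\mu_{e},
\end{equation}
where $\mathcal{E}$ is a sum of terms
\begin{equation}\label{errors}
h*T,\qquad\partial h*Z_{p},\qquad h*h*A_{e},\qquad h*\partial h,
\end{equation}
and $*$ denotes contractions whose coefficients are universal smooth functions
of $h$ and $\nu_{e}$.
\end{lem}

\begin{proof}
We work in the Euclidean metric and write $\nu=\nu_{e}$. Greek indices refer
to an orthonormal frame of $T\Sigma$, and commas denote ambient derivatives.
Taylor expansion of \eqref{AAe} shows that, up to terms of the last two types
in \eqref{errors}, $H-H_{e}$ equals
\[
\ell=\tfrac12H_{e}h_{\nu\nu}-h_{\alpha\beta}(A_{e})_{\alpha\beta}
-h_{\alpha\nu,\alpha}+\tfrac12h_{\alpha\alpha,\nu}.
\]
The tangent field $\xi=h_{\alpha\nu}e_{\alpha}$ has
$\dv_{\Sigma}\xi=h_{\alpha\nu,\alpha}+h_{\alpha\beta}(A_{e})_{\alpha\beta}-H_{e}h_{\nu\nu}$,
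and $U\cdot\nu=h_{\alpha\nu,\alpha}-h_{\alpha\alpha,\nu}$. So
$-2\ell=\dv_{\Sigma}\xi+h_{\alpha\beta}(A_{e})_{\alpha\beta}+U\cdot\nu$.
For a constant vector $b$, integration by parts gives
\[
2\int_{\Sigma}\ell\,b\cdot\nu\,d\mu_{e}
=\int_{\Sigma}\Bigl(A_{e}(\xi,b^{\top})
-h_{\alpha\beta}(A_{e})_{\alpha\beta}\,b\cdot\nu
-(U\cdot\nu)\,b\cdot\nu\Bigr)d\mu_{e}.
\]
Substitute $A_{e}=\lambda^{-1}\delta+T$, and in the last term substitute
$b\cdot\nu=b\cdot(x-p)/\lambda+b\cdot Z_{p}$. Up to terms of the first two
types in \eqref{errors}, the integrand becomes $\lambda^{-1}Y\cdot\nu$, where
\[
Y_{i}=h_{ij}b_{j}-h_{jj}b_{i}-\bigl(b\cdot(x-p)\bigr)U_{i}.
\]
Now $\dv Y=-\bigl(b\cdot(x-p)\bigr)\cR$ and
$\int_{\Sigma}H_{e}\nu\,d\mu_{e}=0$. The divergence theorem gives
\eqref{flux}.
\end{proof}

\paragraph{Proof of Theorem \ref{pinching}.}
Consider any sequence of stable CMC hypersurfaces enclosing $K'$ with
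$r_{0}\to\infty$. By Lemma \ref{size}, $\lambda\to\infty$. Take $p$ from
Theorem \ref{pointwise}. The left side of \eqref{flux} is zero because $H$ is
constant. By Theorem \ref{pointwise} and Lemma \ref{size},
\[
\int_{\Sigma}|\mathcal{E}|\,d\mu_{e}\leq C\int_{\Sigma}|x|^{-1-2q}d\mu_{e}
\leq Cr_{0}^{k-1-2q}\to0.
\]
Since $B_{r_{0}}\subset\Omega\subset B_{C\lambda}$, dominated convergence and
\eqref{totalR} give
\[
\int_{\Omega}\frac{x}{\lambda}\,\cR\,dx\to0,\qquad
\int_{\Omega}\cR\,dx\to2k\omega m.
\]
So \eqref{flux} and $m\neq0$ imply $p/\lambda\to0$. Theorem \ref{pointwise}
also gives $|x-p|=(1+O(r_{0}^{-q}))\lambda$ on $\Sigma$. Hence
$r_{0}/\lambda\to1$ and $r_{1}/\lambda\to1$.

By the estimate for $\nu_{e}$, radial projection from $p$ is a local
diffeomorphism from $\Sigma$ to the unit sphere $\Sk$. It is a diffeomorphism,
since $\Sigma$ is closed and connected and $\Sk$ is simply connected. This
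proves the theorem. \qed

\medskip
For later use we note what Theorem \ref{pointwise} says once $|x|$ is known to
be comparable to $\lambda$:
\begin{equation}\label{graph}
\Sigma=\{p+\lambda(1+u(\theta))\theta:\theta\in\Sk\},\qquad
\|u\|_{C^{2}}\leq C\lambda^{-q},\qquad|p|=o(\lambda).
\end{equation}

\section{Uniqueness}

In this section $\lambda$ is large, $|p|\leq\lambda/2$ and $\eps=\lambda^{-q}$.
Note that $\eps^{2}\lambda^{k-1}\to0$. All error terms are uniform in $p$. We
write $D$ for the derivative with respect to $(p,\lambda)$ at fixed $\theta$,
and $D_{b}$ for the derivative with respect to $p$ in the direction $b$.

Fix $s>k$, so that $W^{2,s}(\Sk)\subset C^{1,\alpha}(\Sk)$ for some
$\alpha>0$. Let $\mathcal{H}(p,\lambda,u)\in L^{s}(\Sk)$ be $\lambda$ times the
mean curvature of the graph $\theta\mapsto p+\lambda(1+u(\theta))\theta$.

\begin{lem}\label{LS}
There is $\eta_{0}>0$ such that, for large $\lambda$, there is exactly one
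pair $(u,a)\in W^{2,s}(\Sk)\times\RR^{n}$ with
\[
\|u\|_{W^{2,s}}\leq\eta_{0},\qquad\int_{\Sk}u\,\theta=0,\qquad
\mathcal{H}(p,\lambda,u)=k+a\cdot\theta.
\]
The function $u$ is smooth, the pair depends smoothly on $(p,\lambda)$, and
\[
\|u\|_{C^{2}}+|a|+\lambda\|Du\|_{W^{2,s}}+\lambda|Da|\leq C\eps.
\]
\end{lem}

\begin{proof}
$\mathcal{H}$ is the mean curvature of the graph of $u$ over $\Sk$ in the
metric $\delta+\sigma$, where $\sigma(y)=h(p+\lambda y)$. Near $\Sk$ we have
$\|\sigma\|_{C^{2}}+\lambda\|D\sigma\|_{C^{1}}\leq C\eps$. By \eqref{AAe},
$\mathcal{H}$ is affine in $\nabla^{2}u$ and involves one derivative of
$\sigma$. So it is a smooth map, and for small $u$
\begin{gather*}
\|\mathcal{H}(p,\lambda,0)-k\|_{L^{s}}
+\lambda\|\partial_{(p,\lambda)}\mathcal{H}\|_{L^{s}}\leq C\eps,\\
\|\partial_{u}\mathcal{H}+\Delta_{\Sk}+k\|_{W^{2,s}\to L^{s}}
\leq C(\eps+\|u\|_{W^{2,s}}).
\end{gather*}
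The operator $\Delta_{\Sk}+k$ is an isomorphism between the subspaces of
$W^{2,s}$ and $L^{s}$ orthogonal to $\theta^{1},\ldots,\theta^{n}$. The
contraction principle and the implicit function theorem give all the claims,
with $\|u\|_{W^{2,s}}$ in place of $\|u\|_{C^{2}}$. Schauder theory then gives
the $C^{2}$ bound and smoothness.
\end{proof}

Denote this graph by $\Sigma_{p,\lambda}$, and put
\[
F(p,\lambda)=\int_{\Sigma_{p,\lambda}}H\nu_{e}\,d\mu_{e}
=\lambda^{-1}\int_{\Sigma_{p,\lambda}}(a\cdot\theta)\,\nu_{e}\,d\mu_{e}.
\]
Then $F=\lambda^{k-1}(\frac{\omega}{n}\mathrm{Id}+O(\eps))a$. So
$\Sigma_{p,\lambda}$ has constant mean curvature, necessarily $k/\lambda$,
exactly when $F=0$. Lemma \ref{LS} also gives
\begin{equation}\label{crude}
\lambda|DF|\leq C\eps\lambda^{k-1}.
\end{equation}

\begin{lem}\label{Fexp}
As $\lambda\to\infty$, for unit vectors $b$,
\begin{align}
F&=k\omega m\,p/\lambda+o(1),\label{F0}\\
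\lambda D_{b}F&=k\omega m\,b
-\frac{\lambda}{2}\int_{\Sigma_{p,\lambda}}R\,(b\cdot\theta)\,\theta\,d\mu_{e}+o(1),\label{F1}\\
\lambda\,\partial_{\lambda}F&=-F
-\frac{\lambda}{2}\int_{\Sigma_{p,\lambda}}R\,\theta\,d\mu_{e}+o(1).\label{F2}
\end{align}
\end{lem}

\begin{proof}
Apply Lemma \ref{fluxlem} to $\Sigma_{p,\lambda}=\partial\Omega$ and pull the
error term back to $\Sk$. By Lemma \ref{LS}, each of $h$, $\lambda\partial h$,
$Z_{p}$ and $\lambda T$ is $O(\eps)$ uniformly, and its image under
$\lambda D$ is $O(\eps)$ in $L^{s}$. This uses only two derivatives of $h$.
Every term of $\lambda\mathcal{E}$ contains two of these factors. The other
factors are bounded, and their images under $\lambda D$ are bounded in
$L^{s}$. Therefore
\[
\Bigl|\int_{\Sigma_{p,\lambda}}\mathcal{E}\,d\mu_{e}\Bigr|
+\lambda\Bigl|D\int_{\Sigma_{p,\lambda}}\mathcal{E}\,d\mu_{e}\Bigr|
\leq C\eps^{2}\lambda^{k-1}=o(1).
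\]
It remains to treat $-\frac{1}{2\lambda}\int_{\Omega}(x-p)\cR\,dx$. Dominated
convergence gives \eqref{F0}. Under $D_{b}$ and $\partial_{\lambda}$ the
boundary moves with Euclidean normal speeds $b\cdot\theta+O(\eps)$ and
$1+O(\eps)$. On the boundary,
\[
x-p=\lambda(\theta+O(\eps)),\qquad\cR=O(\eps\lambda^{-2}),\qquad
\cR-R=O(\eps^{2}\lambda^{-2}).
\]
Differentiating the integral and using \eqref{totalR} gives \eqref{F1} and
\eqref{F2}, since the errors in the boundary terms are
$O(\eps^{2}\lambda^{k-1})$.
\end{proof}

\begin{lem}\label{stab}
Suppose $F(p,\lambda)=0$, and let $\Sigma=\Sigma_{p,\lambda}$. There are
functions $\phi_{b}$ of mean zero, linear in $b\in\RR^{n}$, with
\[
Q(\phi_{b})=b\cdot D_{b}F+o(\lambda^{-1})|b|^{2}.
\]
Every function $f$ of mean zero can be written as $\phi_{b}+w$ so that
\[
Q(f)\geq b\cdot D_{b}F-o(\lambda^{-1})|b|^{2}
+\tfrac12\lambda^{-2}\int_{\Sigma}w^{2}d\mu.
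\]
\end{lem}

\begin{proof}
Let $\psi_{b}=b\cdot\theta+O(\eps|b|)$ be the normal speed of
$t\mapsto\Sigma_{p+tb,\lambda}$ in the metric $g$. Then
\[
-L\psi_{b}=D_{b}H=\lambda^{-1}D_{b}a\cdot\theta=O(\eps\lambda^{-2}|b|).
\]
Since $a=0$, we have
$b\cdot D_{b}F=\int_{\Sigma}D_{b}H\;b\cdot\nu_{e}\,d\mu_{e}$. This differs
from $Q(\psi_{b})$ by $O(\eps^{2}\lambda^{k-2}|b|^{2})$. Put
$\phi_{b}=\psi_{b}-\bar{\psi}_{b}$. We have $\bar{\psi}_{b}=O(\eps|b|)$ and
$L1=(k+O(\eps))\lambda^{-2}$, so
\[
L\phi_{b}=O(\eps\lambda^{-2}|b|),\qquad
Q(\phi_{b})=Q(\psi_{b})+O(\eps^{2}\lambda^{k-2}|b|^{2}).
\]
As $\eps^{2}\lambda^{k-2}=o(\lambda^{-1})$, the first claim follows.

Write $f=\phi_{b}+w$ with $w$ orthogonal in $L^{2}(d\mu)$ to $1$ and to all
the functions $\phi_{b'}$. The first eigenvalue of $-\Delta_{\Sk}$ above $k$
is $2n$, and the induced metric is $(1+O(\eps))\lambda^{2}g_{\Sk}$. Hence
$Q(w)\geq\lambda^{-2}\int_{\Sigma}w^{2}d\mu$ for large $\lambda$. The cross
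term satisfies
\[
2\Bigl|\int_{\Sigma}wL\phi_{b}\,d\mu\Bigr|
\leq\tfrac12\lambda^{-2}\int_{\Sigma}w^{2}d\mu+C\eps^{2}\lambda^{k-2}|b|^{2},
\]
and the second claim follows.
\end{proof}

\paragraph{Proof of Theorem \ref{unique}.}
Let $\Sigma$ be a stable CMC hypersurface enclosing a large compact set, and
write it as in \eqref{graph} with $\lambda=k/H$. If we move the center to
$p+\lambda z$ with $z=O(\eps)$, the graph function remains $O(\eps)$ in
$C^{2}$ and equals $u-z\cdot\theta+O(\eps^{2})$ in $C^{0}$. By Brouwer's
theorem we can choose $z$ so that it is orthogonal to
$\theta^{1},\ldots,\theta^{n}$. Calling the new center $p$ again, we get from
Lemma \ref{LS}
\begin{equation}\label{reduce}
\Sigma=\Sigma_{p,\lambda},\qquad F(p,\lambda)=0,\qquad|p|=o(\lambda).
\end{equation}

By \eqref{threshold} there is $\kappa\in(0,2nk)$ with $R/m\leq\kappa|x|^{-n}$
near infinity. Fix $\tau\in(0,\frac12)$ with $\kappa(1-\tau)^{-n}<2nk$. Since
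$\int_{\Sk}(b\cdot\theta)^{2}=\omega|b|^{2}/n$, \eqref{F1} gives, for
$|p|\leq\tau\lambda$ and large $\lambda$,
\begin{equation}\label{convex}
\frac{\lambda}{m}\,b\cdot D_{b}F
\geq\omega\Bigl(k-\frac{\kappa}{2n(1-\tau)^{n}}-o(1)\Bigr)|b|^{2}\geq c|b|^{2}.
\end{equation}
If $m<0$, Lemma \ref{stab} shows that the hypersurface in \eqref{reduce} is
unstable. This proves the second assertion.

Let $m>0$. By \eqref{convex}, $F(\cdot,\lambda)$ is injective on the ball
$|p|\leq\tau\lambda$. By \eqref{F0}, $p\cdot F>0$ on the boundary of this
ball. So $F(\cdot,\lambda)$ has exactly one zero $p(\lambda)$ in the ball. It
is smooth in $\lambda$ by \eqref{convex}, and it is $o(\lambda)$ by
\eqref{F0}. Put $\Sigma_{\lambda}=\Sigma_{p(\lambda),\lambda}$. These spheres
are strictly stable by Lemma \ref{stab}, and by \eqref{reduce} they include
every stable CMC hypersurface enclosing a large compact set.

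The normal speed of $\lambda\mapsto\Sigma_{\lambda}$ is
\begin{equation}\label{speed}
1+p'\cdot\theta+O(\eps+\eps|p'|).
\end{equation}
By \eqref{convex} and \eqref{crude},
$|p'|\leq C\lambda|\partial_{\lambda}F|\leq C\eps\lambda^{k-1}$, so
$\eps|p'|\to0$. Since $\int_{\Sk}\theta=0$, the enclosed volume has derivative
$(1+o(1))\omega\lambda^{k}>0$. If $R=o(|x|^{-n})$, then \eqref{F2} gives
$p'\to0$. In that case \eqref{speed} is positive, and the $\Sigma_{\lambda}$
form a foliation. \qed

\paragraph{Proof of Corollary \ref{foliations}.}
In each of these settings the metric is $C_{q}^{2}$-AF and $R=o(|x|^{-n})$, so
Theorem \ref{unique} applies. The leaves constructed there are stable and
enclose $K$ once their mean curvature is small. They therefore agree with the
$\Sigma_{\lambda}$ for large $\lambda$, and it suffices to enlarge $K$. \qed

\section{Isoperimetric regions}

For a ball $B=B_{\lambda}(p)$ we write $t=|x-p|$ and $\theta=(x-p)/t$. For a
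set $E\subset\RR^{n}$ of finite perimeter, with reduced boundary
$\partial^{*}E$, put
\[
\beta^{2}=\int_{\partial^{*}E}|\nu_{e}-\theta|^{2}d\mu_{e}.
\]
The theorem of Fusco and Julin \cite[Theorem 1.1]{FJ} says that if
$|E|=|B_{\lambda}|$, then $p$ can be chosen so that
\begin{equation}\label{FJ}
\beta^{2}+\lambda^{k-2n}|E\triangle B|^{2}
\leq C(n)\bigl(P_{e}(E)-\omega\lambda^{k}\bigr).
\end{equation}
We will use the left side to absorb the errors caused by $h$. Let $\rho\geq1$
and $w=(\rho^{2}+|x|^{2})^{-1/2}$. In the next two lemmas $C$ is independent
of $\rho$, and all integrals are Euclidean. We apply the divergence theorem on
$E$ to bounded vector fields which are smooth away from $p$ and have
divergence $O(1+t^{-1})$. This is justified by cutting off near $p$ and near
infinity.

\begin{lem}\label{absorb}
If $|E|=|B|$ and $\lambda$ is large in terms of $\rho$, then
\begin{multline*}
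\int_{\partial^{*}E}\bigl(w^{q}|\nu_{e}-\theta|+w^{2q}\bigr)
+\int_{E\triangle B}\bigl(w^{1+q}+t^{-1-q}+\lambda^{-1-q}\bigr)\\
\leq C\rho^{-q}\beta^{2}+C_{\rho}\lambda^{k-2q}.
\end{multline*}
\end{lem}

\begin{proof}
We have $1=\theta\cdot\nu_{e}+\frac12|\nu_{e}-\theta|^{2}$ and
$|\dv(w^{2q}\theta)|\leq C(|x|^{-1-2q}+t^{-1-2q})$. By rearrangement, the
integral of the last function over $E$ is at most $C\lambda^{k-2q}$. So
\[
\int_{\partial^{*}E}w^{2q}\leq C\lambda^{k-2q}+\rho^{-2q}\beta^{2}.
\]
Since
$w^{q}|\nu_{e}-\theta|\leq\rho^{-q}|\nu_{e}-\theta|^{2}+\rho^{q}w^{2q}$, this
bounds the boundary integral.

Next, $\dv\theta=k/t$ and the isoperimetric inequality give
\[
\frac{\beta^{2}}{2}=P_{e}(E)-\int_{E}\frac{k}{t}
\geq\int_{B}\frac{k}{t}-\int_{E}\frac{k}{t}
=k\int_{E\triangle B}\Bigl|\frac1t-\frac1\lambda\Bigr|.
\]
We have $t^{-1-q}+\lambda^{-1-q}\leq\rho^{-q}|t^{-1}-\lambda^{-1}|$ outside
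the set $\{t\leq C\rho\}\cup\{|t-\lambda|\leq C\rho^{q}\lambda^{1-q}\}$. The
integral of $t^{-1-q}+\lambda^{-1-q}$ over that set is at most
$C_{\rho}\lambda^{k-2q}$. This bounds the last two terms.

It remains to prove that
\begin{equation}\label{green}
\int_{E\triangle B}w^{1+q}\leq C\int_{\partial^{*}E}w^{q}|\nu_{e}-\theta|
+C\int_{E\triangle B}t^{-1-q}.
\end{equation}
The sphere $S_{t}=\partial B_{t}(p)$ has area at most $Cr^{k}$ in any ball of
radius $r$. Since $1+q<k$, the mean value $v(t)$ of $w^{1+q}$ on $S_{t}$ is at
most $Ct^{-1-q}$. On each $S_{t}$ solve $\Delta_{S_{t}}\psi=w^{1+q}-v(t)$, and
let $Y=\nabla^{S_{t}}\psi$. This field is smooth on $\RR^{n}\setminus\{p\}$,
with $Y\cdot\theta=0$ and $\dv Y=w^{1+q}-v$. The gradient bound for the Green
function of the sphere gives
\[
|Y(x)|\leq C\int_{S_{t}}|x-y|^{1-k}w(y)^{1+q}\,d\mu_{e}(y)\leq Cw(x)^{q}.
\]
To see the last inequality, let $d=1/w(x)$. The integrand is at most
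$Cd^{-1-q}|x-y|^{1-k}$ where $|x-y|\leq d/2$, at most $Cd^{1-k}|y|^{-1-q}$ on
the rest of $\{|y|\leq2d\}$, and at most $C|y|^{-k-q}$ where $|y|>2d$. Each
part contributes at most $Cd^{-q}$.

For $\zeta\in C_{c}^{\infty}(0,\infty)$ with $|\zeta|\leq1$, the divergence
theorem for $\zeta(t)Y$ on $E$ and on $B$ gives
\[
\int(\chi_{E}-\chi_{B})\,\zeta(t)\,(w^{1+q}-v)
=\int_{\partial^{*}E}\zeta\,Y\cdot(\nu_{e}-\theta)
\leq C\int_{\partial^{*}E}w^{q}|\nu_{e}-\theta|.
\]
Letting $\zeta(t)$ tend to the sign of $t-\lambda$ proves \eqref{green}.
\end{proof}

Let $I_{e}(V)=\omega(nV/\omega)^{k/n}$ be the Euclidean isoperimetric profile.
Thus $I_{e}(V)=\omega\Lambda^{k}$ when $V=\omega\Lambda^{n}/n$.

\begin{lem}\label{deficit}
There are $\rho,c>0$ such that, for every $E\subset M$ of finite perimeter and
volume $V$, there is $p\in\RR^{n}$ with
\[
P(E)-I_{e}(V)\geq-\frac{k\omega}{2}m\Lambda\Bigl(1-\frac{|p|^{2}}{\Lambda^{2}}\Bigr)_{+}
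+c\Lambda^{k-2n}\bigl|(E\setminus M_{\rho})\triangle B_{\Lambda}(p)\bigr|^{2}-o(\Lambda)
\]
as $V\to\infty$, uniformly in $E$. If $E=M_{r}$, then
$P(E)-I_{e}(V)=-\frac{k\omega}{2}m\Lambda+o(\Lambda)$.
\end{lem}

\begin{proof}
Replace $E$ by $E\setminus M_{\rho}$. This increases the perimeter by at most
$C_{\rho}$ and changes the volume by at most $C_{\rho}$. Cut off $h$ so that
it vanishes on $B_{\rho/2}$ and is unchanged outside $B_{3\rho/4}$. Then
$|h|\leq Cw^{q}$ and $|\partial h|\leq Cw^{1+q}$ on $\RR^{n}$, and
\eqref{totalR} still holds. Define $\lambda$ by $|E|=|B_{\lambda}|$, and choose
$B=B_{\lambda}(p)$ as in \eqref{FJ}.

Let $f=\frac12(h_{ii}-h(\theta,\theta))$. The area element of $g$ on
$\partial^{*}E$ is
\[
(\det g)^{1/2}(g^{ij}\nu_{e}^{i}\nu_{e}^{j})^{1/2}
=1+f\,\theta\cdot\nu_{e}+O\bigl(w^{q}|\nu_{e}-\theta|+w^{2q}\bigr).
\]
Also $\vol(E)=|E|+\frac12\int_{E}h_{ii}+O(\lambda^{n-2q})$, and by concavity
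\begin{equation}\label{concave}
I_{e}(\vol(E))\leq\omega\lambda^{k}+\frac{k}{\lambda}\bigl(\vol(E)-|E|\bigr).
\end{equation}
The function $\Psi=\dv(f\theta)-\frac{k}{2\lambda}h_{ii}$ satisfies
$|\Psi|\leq C(w^{1+q}+t^{-1-q}+\lambda^{-1-q})$. We apply the divergence
theorem to $f\theta$, and use Lemma \ref{absorb} to bound the errors and to
replace $\int_{E}\Psi$ by $\int_{B}\Psi$. This gives
\[
P(E)-I_{e}(\vol(E))\geq P_{e}(E)-\omega\lambda^{k}+\int_{B}\Psi
-C\rho^{-q}\beta^{2}-C_{\rho}\lambda^{k-2q}.
\]
By \eqref{FJ} we can fix $\rho$ so large that
$C\rho^{-q}\beta^{2}\leq\frac12(P_{e}(E)-\omega\lambda^{k})$.

Two integrations by parts give
\[
\int_{B}(\lambda^{2}-t^{2})\cR=2\int_{B}(x-p)\cdot U
=-4\lambda\int_{\partial B}f+2k\int_{B}h_{ii}=-4\lambda\int_{B}\Psi.
\]
The functions $(1-t^{2}/\lambda^{2})_{+}$ and $(1-|p|^{2}/\lambda^{2})_{+}$
differ by at most $\min\{1,2|x|/\lambda\}$. By \eqref{totalR} we obtain,
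uniformly in $p$,
\[
\int_{B}\Psi=-\frac{k\omega}{2}m\lambda
\Bigl(1-\frac{|p|^{2}}{\lambda^{2}}\Bigr)_{+}+o(\lambda).
\]
Since $k-2q<1$, \eqref{FJ} yields the stated inequality with $\lambda$ in
place of $\Lambda$ on the right. We may exchange the two, because
$\lambda/\Lambda=1+O(\Lambda^{-q})$ and hence
$\Lambda^{k-2n}|B_{\lambda}\triangle B_{\Lambda}|^{2}=O(\Lambda^{k-2q})$.

For the last claim, use the same expansions with $E=B=B_{r}(0)$, whose volume
differs from that of $M_{r}$ by a constant. Here $\nu_{e}=\theta$, and all the
error terms, including the one in \eqref{concave}, are $O(r^{k-2q})$.
\end{proof}

\paragraph{Proof of Theorem \ref{iso}.}
Balls moving off to infinity show that $I\leq I_{e}$. Together with Lemma
\ref{deficit} this proves \eqref{profile}.

Let $m>0$ and let $V$ be large. If $\vol(E)=V$ and $P(E)\leq I(V)+1$, then
\eqref{profile} and Lemma \ref{deficit} force $|p|=o(\Lambda)$ and
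\begin{equation}\label{close}
\vol(E\triangle M_{\Lambda})=o(V).
\end{equation}
We also claim that
\begin{equation}\label{adjust}
I(V)\leq P(G)+C\Lambda^{-1}|\vol(G)-V|\qquad\text{if }|\vol(G)-V|\leq V/2.
\end{equation}
We may assume $P(G)\leq I(V)\leq\omega\Lambda^{k}$. Let $G_{s}$ be the image of
$G$ under the flow of a smooth vector field on $M$ which equals
$x^{i}\partial_{i}$ near infinity. Then
$\frac{d}{ds}\vol(G_{s})\geq2\vol(G_{s})-C$ and $P(G_{s})\leq e^{C|s|}P(G)$.
So the volume $V$ is reached at a time $|s|\leq2|\vol(G)-V|/V$, and
\eqref{adjust} follows.

Let $E_{i}$ be a minimizing sequence which converges in $L_{loc}^{1}$ to a set
$\Omega$, and let $v=V-\vol(\Omega)\geq0$. By \eqref{close}, $v=o(V)$. After
passing to a subsequence, the coarea formula gives radii $t_{i}\to\infty$ such
that the area of $E_{i}\cap\partial M_{t_{i}}$ and the volume of
$(E_{i}\triangle\Omega)\cap M_{t_{i}}$ tend to $0$. Cut $E_{i}$ along
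$\partial M_{t_{i}}$. Lower semicontinuity for the inner part and the Euclidean
isoperimetric inequality for the outer part give
$I(V)\geq P(\Omega)+I_{e}(v)$. By \eqref{adjust}, $I_{e}(v)\leq Cv/\Lambda$.
As $v=o(V)$, this forces $v=0$. So minimizers exist.

Let $\Omega$ be any minimizer, and rescale by $\Lambda^{-1}$. On the shell
$\{\frac18<|y|<8\}$ the metrics converge in $C^{2}$ to $\delta$, and by
\eqref{close} the sets converge in $L^{1}$ to the unit ball. By
\eqref{adjust}, the rescaled sets satisfy
$P(\Omega)\leq P(G)+C\vol(G\triangle\Omega)$ whenever $G\triangle\Omega$ lies
in a ball of a small fixed radius. For such almost minimizers, $L^{1}$
convergence to a smooth set implies local $C^{1}$ convergence of the
boundaries. This is the standard consequence of the density estimates and the
small excess regularity theorem, valid in every dimension; see
\cite[Part III]{Maggi}, and \cite{DuS} for variable coefficients. So in
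$\{\Lambda/4\leq|x|\leq4\Lambda\}$ the set $\Omega$ is the region inside a
single radial graph, on which $|x|=(1+o(1))\Lambda$.

Let $G_{1}=M_{\Lambda/2}\setminus\Omega$ and
$G_{2}=\Omega\setminus M_{2\Lambda}$. Both have volume $o(V)$. Applying
\eqref{adjust} to $(\Omega\cup G_{1})\setminus G_{2}$, we get
\[
P(G_{1})+P(G_{2})\leq C\Lambda^{-1}\bigl(\vol(G_{1})+\vol(G_{2})\bigr).
\]
The Sobolev inequality of the connected asymptotically flat manifold $M$ gives
$P(G_{i})\geq c\vol(G_{i})^{k/n}$. Hence both sets are null, and
$\partial\Omega$ is the radial graph. By minimality it is a smooth stable CMC
sphere. Under \eqref{threshold}, Theorem \ref{unique} shows that it is one of
the $\Sigma_{\lambda}$, and that $\lambda$ is determined by $V$. \qed

\paragraph{Proof of Theorem \ref{sharp}.}
Choose $\chi_{0}\in C_{c}^{\infty}(-1,1)$ with $0\leq\chi_{0}\leq1=\chi_{0}(0)$,
and put
\[
\chi(r)=\sum_{j\geq j_{0}}\chi_{0}\bigl(j^{2}(\log r-j)\bigr),
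\]
where $j_{0}\geq2$ is so large that $n\int_{0}^{\infty}\chi(t)\,dt/t<1$. Let
$\zeta$ be smooth and nondecreasing, with $\zeta=0$ where $r^{n-2}\leq4|m|$
and $\zeta=1$ for large $r$. Define
\[
\mathfrak{m}(r)=m\,\zeta(r)\Bigl(1-n\int_{r}^{\infty}\chi(t)\frac{dt}{t}\Bigr),
\qquad
g=\frac{dr^{2}}{1-2\mathfrak{m}(r)r^{2-n}}+r^{2}g_{\Sk}.
\]
Each $(r\partial_{r})^{l}\chi$ grows at most like a power of $\log r$, and
$R=2k\,\mathfrak{m}'r^{1-n}$ is integrable. So $g$ is $C_{q}^{2}$-AF for all
$q\in(\frac{n-2}{2},n-2)$, and its mass is $m$. We have $R/m\geq0$ everywhere,
and $r^{n}R/m=2nk\chi(r)$ for large $r$. Thus the two sides of
\eqref{threshold} are equal.

The centered sphere of radius $r$ has constant mean curvature, and
\[
|A|^{2}=kr^{-2}-2k\,\mathfrak{m}r^{-n},\qquad
Ric(\nu,\nu)=k\,\mathfrak{m}'r^{1-n}-k(n-2)\,\mathfrak{m}r^{-n}.
\]
So the lowest eigenvalue of $-L$ on functions of mean zero is
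$kr^{-n}(n\mathfrak{m}-r\mathfrak{m}')$. At $r=e^{j}$ with $j$ large, this is
$nkr^{-n}(\mathfrak{m}(r)-m)$, which is nonzero and has the sign of $-m$.

If $m<0$, these spheres are strictly stable, as required. If $m>0$, they are
unstable. By Theorem \ref{iso} there is an isoperimetric region with the
volume of $\{r\leq e^{j}\}$, bounded by a stable CMC sphere with
$r_{0}=(1+o(1))e^{j}$. This sphere is not a centered one, since the only
centered sphere enclosing that volume is unstable. Its orbit under $SO(n)$ is
therefore infinite, and all members of the orbit have the same mean curvature
and bound isoperimetric regions of the same volume. \qed

\end{document}
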